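# Games Against Nature in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Games against nature are a basic model of sequential decisions under uncertainty. They describe both planning in Markov decision processes and the optimal prover of an interactive proof. However, the classical method for estimating the value of an $m$-round game from a simulator costs $m^{O(m)}$ times more than enumerating the player's moves. We reduce this overhead to $2^{O(m)}$ by restricting expensive evaluations to random subsets of nature's moves and to anchor sets of the player's moves. As a result, a language with a public-coin proof in which the prover sends $b$ bits can be decided in randomized time $2^{O(b)}\mathrm{poly}(n)$. This removes the logarithm from the $2^{O(b\log b)}\mathrm{poly}(n)$ bound of Goldreich and Håstad, and is optimal under the randomized Exponential Time Hypothesis. In addition we determine, up to an absolute constant factor, the sample complexity exponent of discounted planning in arbitrary state spaces.

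## 1 Introduction

In a game against nature a player alternates with a random opponent and tries to maximize the expected payoff (Papadimitriou, 1985). If nature has no choices, the value can be found by trying all $N$ sequences of actions. If the player has no choices, it can be estimated to accuracy $\varepsilon$ from $\varepsilon^{-2}$ samples. When both have choices the two tasks are nested inside one another $m$ times, and the classical algorithms pay a large price at every level.

This price has left a gap in two literatures. Goldreich and Håstad (1998) showed that a language with an interactive proof of total communication $b$ can be decided in randomized time $2^{O(b)}\mathrm{poly}(n)$. When only the prover's communication is bounded by $b$, their bound for public-coin proofs is $2^{O(b\log b)}\mathrm{poly}(n)$. This leaves open whether a prover who sends $O(\log n)$ bits can prove anything outside BPP. Likewise, the sparse sampling planner of Kearns, Mansour and Ng (2002) costs $m^{O(m)}$ at horizon $m$, while their lower bound is only $2^{\Omega(m)}$.

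In this work we close the first gap and reduce the second to a constant in the base of the exponential. Our algorithm for game trees resembles Subset wTGS, an MCMC sampler for variable selection due to Jankowiak (2022). Our contributions include:

1. We estimate the value of any $m$-round game with $2^{O(m)}N\varepsilon^{-2-\kappa}$ simulator calls, for any fixed $\kappa>0$. At least $\Omega(N\varepsilon^{-2})$ calls are necessary.
2. We decide languages with $b$-bit public-coin provers in time $2^{O(b)}\mathrm{poly}(n)$, for any number of rounds. With an NP oracle the same holds for private coins.
3. We bound the sample complexity exponent of planning with $K$ actions and discount $\gamma$. The bound is tight up to an absolute constant factor, and up to a factor $1+o(1)$ as $K\to\infty$.
4. We show that entropy-regularized planning has sample complexity $O(\varepsilon^{-2})$ for every fixed discount and temperature.

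## 2 Background

### 2.1 Problem setup

Every state $s$ has a height $h\in\{0,\dots,m\}$. A state of height $0$ carries a payoff $V(s)\in[0,1]$. At height $h\ge1$ the player has $K_h$ actions, and we define

$$
\begin{aligned}
&\text{[transition]} && (R,s')\sim \mathsf P(\cdot\mid s,a)\\
&\text{[action value]} && Q(s,a)=\mathbb E\,[(1-\gamma)R+\gamma V(s')]\\
&\text{[state value]} && V(s)=\max_a Q(s,a).
\end{aligned}
\tag{1}
$$

Here $R\in[0,1]$ is a reward, $s'$ has height $h-1$, and $\gamma\in(0,1]$ is a discount. All values lie in $[0,1]$. When $\gamma=1$ only the final payoff counts. We write $N=\prod_{h=1}^mK_h$.

We access the game through a *simulator*. One call returns an independent draw from $\mathsf P(\cdot\mid s,a)$, or the payoff of a state of height $0$. The number of states is unrestricted, so the same state may never be seen twice.

We write $\|X\|=(\mathbb E X^2)^{1/2}$. An estimate $\hat x$ of $x$ has *error* $\|\hat x-x\|$.

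### 2.2 Sparse sampling

The algorithms of Goldreich and Håstad and of Kearns et al. replace each expectation in Eqn. 1 by an average over fresh samples. Noise becomes bias when it passes through a maximum, and the biases of successive rounds add. Each round is therefore given an error budget of $\varepsilon/m$, which requires about $(m/\varepsilon)^2$ samples per action. Every sample is expanded in full, so the overhead is $(m/\varepsilon)^{O(m)}$, up to logarithmic factors per round.

### 2.3 Subset wTGS

Jankowiak (2022) faces a related difficulty. The informed sampler of Zanella and Roberts (2019) computes $P$ expensive conditional probabilities per iteration. Subset wTGS avoids this cost as follows.

- An auxiliary random subset $\mathcal S$ decides which expensive quantities are computed, and importance weights compensate for the choice.
- Outside $\mathcal S$ a cheap surrogate takes their place. This is called partial Rao-Blackwellization.
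- An anchor set $\mathcal A$, chosen from running estimates, keeps the effort on the most promising indices.

Our algorithm resembles this design, but uses none of the results proved about it.

## 3 The many-round regime: Subset Planning

In a game tree the expensive quantity is an accurate value for a child state. We would like to compute it for only a constant number of nature's moves, whatever $m$ and $\varepsilon$ are.

**Random subsets.** Draw a pool of $P$ transitions. Suppose that each has an expensive estimate $Y_i$ and a cheap estimate $\tilde Y_i$. For a uniformly random subset $\mathcal S$ of size $S$, the quantity

$$
\frac1P\sum_{i=1}^P\Big\{\tilde Y_i+\frac PS\,\mathbb 1(i\in\mathcal S)\,(Y_i-\tilde Y_i)\Big\}
\tag{2}
$$

has the same mean as $Y_i$. Crucially, the importance weight $P/S$ multiplies only a small difference. If both estimates have error $O(\delta)$, a subset of constant size contributes noise $O(\delta)$.

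We apply Eqn. 2 again to the cheap estimates, doubling the tolerated error each time. This produces nested subsets $\mathcal S_0\subseteq\mathcal S_1\subseteq\cdots$ and a multilevel Monte Carlo estimator in the sense of Heinrich (2001) and Giles (2008). Fix $\kappa\in(0,1]$ and set

$$
z=2+\kappa,\qquad c=\frac{9}{(1-2^{-\kappa/4})^{2}}.
$$

The size $n_l$ of $\mathcal S_l$ is the least power of two that is at least $c\,2^{(2+\kappa/2)l}$.

**Anchor sets.** Treating all actions alike would require extra accuracy to control the largest of $K_h$ errors. Instead we keep an anchor set of actions and repeatedly discard its worse half. This is the median elimination scheme of Even-Dar, Mannor and Mansour (2002), which we analyze using second moments only. It makes the cost linear in $K_h$.

> **Algorithm 1: Subset Planning.** Every call uses fresh randomness.
>
> $\mathrm{Value}(s,\delta)$
> 1. If $\delta\ge\frac12$, return $\frac12$. Otherwise, if $s$ has height $0$, return its payoff.
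> 2. Let $\mathcal A_0$ contain all actions at $s$.
> 3. For $r=0,1,\dots$, while $|\mathcal A_r|>1$: compute $q_a=\mathrm{Mean}(s,a,2^{-r/6}\delta/24)$ for each $a\in\mathcal A_r$. Let $\mathcal A_{r+1}$ contain the $\lceil|\mathcal A_r|/2\rceil$ actions with the largest $q_a$.
> 4. Let $\hat a$ be the remaining action. Return $\mathrm{Mean}(s,\hat a,\delta/24)$.
>
> $\mathrm{Mean}(s,a,\delta)$
> 1. Let $\eta_l=2^{l-1}\delta$, and let $L$ be the least index with $\eta_L\ge\frac12$.
> 2. Draw a pool of $n_{L-1}$ transitions $(R_i,s_i')$ from $\mathsf P(\cdot\mid s,a)$. Let $\mathcal S_l$ index the first $n_l$ of them.
> 3. For $0\le l<L$ and $i\in\mathcal S_l$, set $Y_{i,l}=(1-\gamma)R_i+\gamma\,\mathrm{Value}(s_i',\eta_l/\gamma)$. Set $Y_{i,L}=\frac12$.
> 4. Return the following number, clipped to $[0,1]$:
> $$\frac12+\sum_{l=0}^{L-1}\frac1{n_l}\sum_{i\in\mathcal S_l}(Y_{i,l}-Y_{i,l+1}).$$

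Since the pool is i.i.d., its first $n_l$ members serve as a uniformly random subset.

**Error and cost.** Algorithm 1 does not divide an error budget among the rounds. Each round may ask the next for a constant factor more accuracy, so the accuracy requested near the leaves is exponentially fine. This is affordable because the cost at every height is proportional to the same power $\delta^{-z}$. A constant factor in accuracy then costs only a constant factor in time.

We define the *cost* of a call as the number of simulator calls and recursive calls to Value that it generates.

**Proposition 1.** *For each $\kappa\in(0,1]$ there is a constant $C_\kappa=O(\kappa^{-3})$, depending only on $\kappa$, with the following property. For every state $s$ of height $h$ and every $\delta>0$, $\mathrm{Value}(s,\delta)$ estimates $V(s)$ with error at most $\delta$. On every execution its cost is at most $T_h\,\delta^{-2-\kappa}$, where*

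$$
T_0=1,\qquad T_h=C_\kappa K_h\,(1+\gamma^{2+\kappa}\,T_{h-1}).
\tag{3}
$$

*In particular $T_m\le(2C_\kappa)^mN$.*

See Sec. A.1–A.3 for the proof. A standard argument shows that the bound is optimal apart from the factor $(2C_\kappa)^m\delta^{-\kappa}$.

**Proposition 2.** *Let $\gamma=1$, $m\ge 1$ and $\varepsilon\le1/16$. An algorithm with error at most $\varepsilon$ on all games with action counts $K_1,\dots,K_m$ makes at least $N/(128\varepsilon^2)$ simulator calls in expectation on one of them.*

See Sec. A.4 for the proof.

## 4 Interactive proofs with laconic provers

Consider an interactive proof for a language $\mathcal L$ with a polynomial-time verifier. On inputs of length $n$ the prover sends $m$ messages of prescribed lengths $b_1,\dots,b_m\ge1$, with total $b\ge m$. The verifier's messages may have any polynomial length.

The proof has *gap* $\varepsilon$ if the maximum acceptance probability is at least $\alpha+\varepsilon$ on inputs in $\mathcal L$ and at most $\alpha$ on other inputs. We assume that $m$, the $b_i$, $\alpha$ and $\varepsilon$ are computable from the input in polynomial time.

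**Corollary 3.** *If $\mathcal L$ has a public-coin proof of this form, then $\mathcal L$ can be decided with bounded error in randomized time*

$$
2^{\,b+O(m)}\,\varepsilon^{-3}\,\mathrm{poly}(n,\log(1/\varepsilon)).
$$

*If the verifier uses private coins, the same holds with an NP oracle.*

See Sec. A.5 for the proof. If the prover may choose the lengths of its nonempty messages, we treat each bit together with an end-of-message flag as one round. The bound is then still $2^{O(b)}\varepsilon^{-3}\mathrm{poly}(n,\log(1/\varepsilon))$.

**Logarithmic provers.** Public-coin proofs with $O(\log n)$ prover bits exist exactly for the languages in BPP, whatever the number of rounds. This remains true when the gap is only $1/\mathrm{poly}(n)$. The bound of Goldreich and Håstad gives this conclusion for $O(\log n/\log\log n)$ bits and a constant gap.

**Optimality.** Under the randomized Exponential Time Hypothesis, every constant-gap public-coin proof for 3-SAT on $v$ variables needs $\Omega(v)$ prover bits. Sending an assignment takes $v$ bits. Hence this lower bound is tight, and under the same hypothesis $2^{O(b)}$ cannot be improved to $2^{o(b)}$.

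## 5 Discounted planning

Now consider an infinite-horizon Markov decision process with $K\ge2$ actions and discount $\gamma<1$. Its optimal values satisfy Eqn. 1 without heights. Let $T^*(\varepsilon)$ be the least worst-case expected number of simulator calls that suffices to estimate $V(s)$ with error $\varepsilon$. The worst case is over all such processes, with arbitrary state spaces. Define

$$
\beta_-=\max\Big\{2,\ \frac{\log K}{\log(1/\gamma)}\Big\},\qquad
\beta_+=\max\Big\{2+\kappa,\ \frac{\log(C_\kappa K)}{\log(1/\gamma)}\Big\}.
$$

**Corollary 4.** *Fix $K$, $\gamma$ and $\kappa\in(0,1]$. As $\varepsilon\to0$,*

$$
\Omega(\varepsilon^{-\beta_-})\;\le\;T^*(\varepsilon)\;\le\;O\big(\varepsilon^{-\beta_+}\log(1/\varepsilon)\big).
$$

*The same number of calls per decision suffices to run a policy whose value is within $\varepsilon$ of optimal at every state.*

See Sec. A.6 for the proof. With $\kappa=1$, the ratio $\beta_+/\beta_-$ is bounded by an absolute constant. With $\kappa=1/\log K$ and $K\ge3$, it is $1+O(\log\log K/\log K)$, uniformly in $\gamma$.

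## 6 Further extensions

**Two players.** Proposition 1 also holds if some states take a minimum in place of a maximum. At such states the anchor set keeps the smallest estimates, and the proof is symmetric.

**Entropy regularization.** Let $\gamma<1$ and $\lambda>0$, and let $\pi_0(\cdot\mid s)$ be a reference policy that we can sample. For a function $p$ on actions define

$$
\Phi(p)=\lambda\log\mathbb E_{a\sim\pi_0}e^{p(a)/\lambda},\qquad
\pi[p](a)\propto\pi_0(a)\,e^{p(a)/\lambda}.
$$

The regularized problem replaces the maximum in Eqn. 1 by $V(s)=\Phi(Q(s,\cdot))$. Its optimal policy is $\pi[Q(s,\cdot)]$. For uniform $\pi_0$ this is the problem of Grill et al. (2019), up to scaling and an additive constant.

Here we can combine subsampling with informed moves. The gap between $V$ and a finite-horizon approximation is an expectation along a single path of informed action choices. We therefore compute the expensive correction only for a small random fraction of the samples, and only along one path.

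**Proposition 5.** *In the regularized problem one can sample a bit with mean exactly $V(s)$, and an action with law exactly $\pi[Q(s,\cdot)]$. The expected number of simulator calls is bounded in terms of $\lambda$ and $\gamma$ alone. Consequently $O(\varepsilon^{-2})$ expected calls suffice to estimate $V(s)$ with error $\varepsilon$.*

See Sec. A.7 for the proof. The rate is optimal, since the problem includes estimating a mean reward.

## 7 Related work

Goldreich and Håstad (1998) proved the bound $\mathrm{poly}(2^b,m^m,n)$ for public coins, and for private coins with an NP oracle. We use their view of a protocol as a game. Goldreich, Vadhan and Wigderson (2002) obtained proofs for the complement language, again with a factor $\mathrm{poly}(m^m)$. Drucker (2020) obtained exponential savings over exhaustive search when nature's moves are single bits. That result and ours are incomparable.

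Kearns et al. (2002) introduced sparse sampling and the tree lower bound that we adapt. Bubeck and Munos (2010) attain the exponent $\beta_-$ for open-loop planning, where the player cannot react to nature. Grill, Valko and Munos (2016) obtain a worst-case exponent that grows with the number of possible next states.

The closest work on planning is by Beck, Jentzen, Kleinberg and Kruse (2023). They use a multilevel Picard scheme to obtain a bound polynomial in $1/\varepsilon$ for arbitrary state spaces. Their sample growth factor is of order $K^2/(1-\gamma)^2$, so as $\gamma\to1$ their exponent has order $\log(K/(1-\gamma))/(1-\gamma)$. Corollary 4 removes the factor $\log(1/(1-\gamma))$. This is the same factor that separates $m^{O(m)}$ from $2^{O(m)}$.

Multilevel estimators for nested expectations of fixed depth appear in Zhou et al. (2023) and Syed and Wang (2023). Neither multilevel Monte Carlo nor median elimination is new here. Our contribution is a joint analysis that loses only an absolute constant per round, together with its consequences. To our knowledge these bounds have not appeared before.

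For regularized planning, Grill et al. (2019) give a bound of $\tilde O(\varepsilon^{-4})$, and Meunier, Reisinger and Zhang (2025) give polynomial bounds for general action spaces. Our proof of Proposition 5 uses the exponential Bernoulli race of Dughmi et al. (2017). Making a sampler exact through rare recursive corrections is an idea from the sampling of spin systems; see Anand and Jerrum (2022), Davies and Tan (2026), and arXiv:2612.31093.

## 8 Discussion

We have shown that nature's moves cost at most a constant factor per round. This settles the time needed to simulate laconic public-coin provers, up to the constant in the exponent and assuming the randomized Exponential Time Hypothesis.

Three limitations remain. First, our constants are large, and we make no claim of practical efficiency. Second, we do not know whether the overhead $2^{O(m)}$ can be reduced to $2^{o(m)}$, so the exact planning exponent for a fixed $K$ remains open. Third, we do not remove the factor $m^m$ from the complementation theorem of Goldreich, Vadhan and Wigderson.

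## References

- K. Anand and M. Jerrum. Perfect sampling in infinite spin systems via strong spatial mixing. *SIAM J. Comput.*, 2022.
- C. Beck, A. Jentzen, K. Kleinberg and T. Kruse. Nonlinear Monte Carlo methods with polynomial runtime for Bellman equations of discrete time high-dimensional stochastic optimal control problems. Preprint, 2023.
- M. Bellare, O. Goldreich and E. Petrank. Uniform generation of NP-witnesses using an NP-oracle. *Inf. Comput.*, 2000.
- S. Bubeck and R. Munos. Open loop optimistic planning. *COLT*, 2010.
- E. Davies and B. Tan. Perfect marginal sampling throughout strict tree uniqueness. arXiv:2612.19537, 2026.
- A. Drucker. An improved exponential-time approximation algorithm for fully-alternating games against nature. *FOCS*, 2020.
- S. Dughmi, J. Hartline, R. Kleinberg and R. Niazadeh. Bernoulli factories and black-box reductions in mechanism design. *STOC*, 2017.
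- E. Even-Dar, S. Mannor and Y. Mansour. PAC bounds for multi-armed bandit and Markov decision processes. *COLT*, 2002.
- *Exact local sampling from coupling independence.* arXiv:2612.31093, 2026.
- M. Giles. Multilevel Monte Carlo path simulation. *Oper. Res.*, 2008.
- O. Goldreich and J. Håstad. On the complexity of interactive proofs with bounded communication. *Inf. Process. Lett.*, 1998.
- O. Goldreich, S. Vadhan and A. Wigderson. On interactive proofs with a laconic prover. *Comput. Complexity*, 2002.
- J.-B. Grill, O. D. Domingues, P. Ménard, R. Munos and M. Valko. Planning in entropy-regularized Markov decision processes and games. *NeurIPS*, 2019.
- J.-B. Grill, M. Valko and R. Munos. Blazing the trails before beating the path: sample-efficient Monte-Carlo planning. *NeurIPS*, 2016.
- S. Heinrich. Multilevel Monte Carlo methods. *Large-Scale Scientific Computing*, 2001.
- M. Jankowiak. Bayesian variable selection in a million dimensions. arXiv:2208.01180, 2022.
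- M. Kearns, Y. Mansour and A. Ng. A sparse sampling algorithm for near-optimal planning in large Markov decision processes. *Mach. Learn.*, 2002.
- M. Meunier, C. Reisinger and Y. Zhang. Efficient learning for entropy-regularized Markov decision processes via multilevel Monte Carlo. Preprint, 2025.
- C. Papadimitriou. Games against nature. *J. Comput. Syst. Sci.*, 1985.
- Y. Syed and G. Wang. Optimal randomized multilevel Monte Carlo for repeatedly nested expectations. *ICML*, 2023.
- G. Zanella and G. Roberts. Scalable importance tempering and Bayesian variable selection. *J. R. Stat. Soc. B*, 2019.
- Z. Zhou, G. Wang, J. Blanchet and P. Glynn. Unbiased optimal stopping via the MUSE. *Stoch. Process. Appl.*, 2023.

## A Appendix

In Sec. A.1 we analyze the random subsets, and in Sec. A.2 the anchor sets. In Sec. A.3 we combine them to prove Proposition 1. In Sec. A.4 we prove the lower bounds. In Sec. A.5 and Sec. A.6 we prove Corollaries 3 and 4. In Sec. A.7 we prove Proposition 5.

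### A.1 Random subsets and importance weights

Let $B=16c/(1-2^{-\kappa/2})$, and note that $B=O(\kappa^{-3})$.

**Lemma 6.** *Suppose that for all states $s'$ of height $h-1$ and all $\eta>0$, $\mathrm{Value}(s',\eta)$ has error at most $\eta$ and cost at most $T\eta^{-z}$. Let $s$ have height $h$ and let $\delta<\frac12$. Then $\mathrm{Mean}(s,a,\delta)$ estimates $Q(s,a)$ with error at most $\delta$ and cost at most $B(1+\gamma^zT)\delta^{-z}$.*

*Proof.* Since $\eta_0=\delta/2<\frac12$, we have $L\ge1$. The sizes $n_l$ are nondecreasing, so the subsets are nested and every term in step 4 has been computed.

Let $W_i=(1-\gamma)R_i+\gamma V(s_i')$. Then $W_i\in[0,1]$ and $\mathbb EW_i=Q(s,a)$. We claim that

$$
\|Y_{i,l}-W_i\|\le\eta_l\qquad(0\le l\le L).
\tag{4}
$$

For $l<L$ this follows from the hypothesis after conditioning on $(R_i,s_i')$. For $l=L$ it holds because $|\frac12-W_i|\le\frac12\le\eta_L$.

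Let $Z$ be the output before clipping. The law of $Y_{i,l}$ does not depend on $i$, so the expectation telescopes to $\mathbb EZ=\mathbb EY_{1,0}$. By Eqn. 4,

$$
|\mathbb EZ-Q(s,a)|\le\eta_0 .
$$

For fixed $l$, the differences $Y_{i,l}-Y_{i,l+1}$ with $i\in\mathcal S_l$ are i.i.d. By Eqn. 4 each has norm at most $3\eta_l=3\cdot2^l\eta_0$. Their average therefore has standard deviation at most

$$
\frac{3\cdot2^l\eta_0}{\sqrt{n_l}}\le\frac{3\eta_0}{\sqrt c}\,2^{-\kappa l/4}.
$$

Different levels are dependent, so we sum their standard deviations using the triangle inequality. The choice of $c$ gives $\|Z-\mathbb EZ\|\le\eta_0$. Hence $\|Z-Q(s,a)\|\le2\eta_0=\delta$. Clipping cannot increase the error, because $Q(s,a)\in[0,1]$.

For the cost, Mean makes $n_{L-1}$ simulator calls and $\sum_{l<L}n_l$ calls to Value. For $l<L$ we have $\eta_l^{-z}\ge4$, so these number at most $\sum_{l<L}n_l\eta_l^{-z}$ in total. Each call to Value at level $l$ generates a further cost of at most $T\gamma^z\eta_l^{-z}$. Finally, $n_l\le2c\,2^{(2+\kappa/2)l}$ and $z\le3$ give

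$$
n_l\,\eta_l^{-z}\le16c\,2^{-\kappa l/2}\,\delta^{-z}.
$$

Summing over $l$ proves the bound. ∎

### A.2 Anchor sets

**Lemma 7.** *Let $s$ have $K$ actions. Suppose that for every action $a$ and every $\eta<\frac12$, $\mathrm{Mean}(s,a,\eta)$ has error at most $\eta$ and cost at most $D\eta^{-z}$. Then for $\delta<\frac12$, $\mathrm{Value}(s,\delta)$ has error at most $\delta$ and cost at most $8\cdot24^3KD\,\delta^{-z}$. Moreover $\|V(s)-Q(s,\hat a)\|\le\delta$.*

*Proof.* Write $\delta_r=2^{-r/6}\delta/24$ and $M_r=\max_{a\in\mathcal A_r}Q(s,a)$. Then $M_0=V(s)$, and the last $M_r$ equals $Q(s,\hat a)$. The sizes $|\mathcal A_r|=\lceil K/2^r\rceil$ are deterministic.

Condition on everything before stage $r$, and let $a^*\in\mathcal A_r$ attain $M_r$. The errors $e_a=q_a-Q(s,a)$ satisfy $\|e_a\|\le\delta_r$.

If $a^*$ survives, then $M_{r+1}=M_r$. Otherwise every $a\in\mathcal A_{r+1}$ has $q_a\ge q_{a^*}$, so $Q(s,a^*)-Q(s,a)\le|e_{a^*}|+|e_a|$. In both cases

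$$
0\le M_r-M_{r+1}\le|e_{a^*}|+\min_{a\in\mathcal A_{r+1}}|e_a|
\le|e_{a^*}|+\Big(\frac1{|\mathcal A_{r+1}|}\sum_{a\in\mathcal A_r}e_a^2\Big)^{1/2}.
$$

Since $|\mathcal A_r|\le2|\mathcal A_{r+1}|$, it follows that $\|M_r-M_{r+1}\|\le(1+\sqrt2)\delta_r$. Summing over $r$ gives

$$
\|V(s)-Q(s,\hat a)\|\le\frac{1+\sqrt2}{1-2^{-1/6}}\cdot\frac{\delta}{24}\le\frac{23}{24}\,\delta .
$$

The final call to Mean adds error at most $\delta/24$.

Stage $r$ runs only if $K/2^r>1$, in which case $|\mathcal A_r|\le2K/2^r$. Also $\delta_r^{-z}\le24^3\,2^{r/2}\delta^{-z}$, because $z\le3$. The total cost is therefore at most

$$
24^3D\,\delta^{-z}\Big(1+2K\sum_{r\ge0}2^{-r/2}\Big)\le8\cdot24^3KD\,\delta^{-z}.\qquad∎
$$

### A.3 Proof of Proposition 1

Set $C_\kappa=8\cdot24^3B$ and argue by induction on $h$.

If $\delta\ge\frac12$, the output $\frac12$ has error at most $\delta$ and cost zero. If $\delta<\frac12$ and $h=0$, the output is exact and the cost is $1\le\delta^{-z}$. If $\delta<\frac12$ and $h\ge1$, apply Lemma 6 with $T=T_{h-1}$ and then Lemma 7 with $D=B(1+\gamma^zT_{h-1})$. This gives Eqn. 3.

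Since $T_{h-1}\ge1$ and $\gamma\le1$, we have $T_h\le2C_\kappa K_hT_{h-1}$. Hence $T_m\le(2C_\kappa)^mN$. ∎

### A.4 Lower bounds

Both lower bounds follow from one testing argument.

Suppose the simulator contains $J$ coins, each call flips at most one of them, and everything else is fixed. In the null instance all coins are fair. In the $j$th alternative, coin $j$ has bias $\frac12+x$ with $x\le\frac14$. Suppose also that each alternative raises the value by $4\varepsilon$.

By Chebyshev's inequality, an estimate with error $\varepsilon$ distinguishes the null from any alternative with failure probability at most $\frac14$ under each. The two laws of the algorithm's observations are thus at total variation distance at least $\frac12$. By Pinsker's inequality their KL divergence is at least $\frac12$.

By the chain rule, this divergence equals the expected number of flips of coin $j$ under the null, multiplied by $-\frac12\ln(1-4x^2)\le4x^2$. Summing over $j$, the expected number of calls under the null is at least

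$$
\frac{J}{8x^2}.
\tag{5}
$$

*Proof of Proposition 2.* Let the first $m-1$ transitions deterministically record the player's actions. Let the last transition flip a coin indexed by the full action sequence, and move to a state with payoff $0$ or $1$ accordingly. Apply Eqn. 5 with $J=N$ and $x=4\varepsilon$. ∎

For discounted planning, take a deterministic $K$-ary tree of depth $H$ with zero rewards. Make each leaf absorbing, with rewards given by its own coin. The root has value $\gamma^H$ times the largest bias. If $\gamma^H\ge16\varepsilon$, then Eqn. 5 applies with $J=K^H$ and $x=4\varepsilon\gamma^{-H}$. Hence

$$
T^*(\varepsilon)\ge\frac{K^H\gamma^{2H}}{128\,\varepsilon^2}.
\tag{6}
$$

### A.5 Proof of Corollary 3

**The game.** We may assume that the verifier's last message is its decision bit. Take $\gamma=1$ and let the states be partial transcripts. An action is the prover's next message. A transition appends the verifier's reply, drawn from its conditional law given the transcript. The payoff is the decision bit. An initial round with a single action accounts for the verifier's first message. The game has $m+1$ rounds and $N=2^b$.

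Given a transcript, the verifier's random tape is uniform on the tapes consistent with it. This holds for every prover strategy, because the prover's messages depend on the tape only through the transcript. Backward induction therefore shows that the value of the root is the maximum acceptance probability.

**The decision.** Run Algorithm 1 with $\kappa=1$ and $\delta=\varepsilon/4$, and accept if the estimate exceeds $\alpha+\varepsilon/2$. By Chebyshev's inequality the answer is wrong with probability at most $\frac14$. By Proposition 1 the cost is $T=2^{b+O(m)}\varepsilon^{-3}$.

**The arithmetic.** A round with $K_h$ actions reduces the requested accuracy by a factor of at most $48K_h^{1/6}$. Thus $L=O(b+\log(1/\varepsilon))$ in every call. All $n_l$ are powers of two with $O(L)$ bits, so all estimates are dyadic numbers with $O(mL)$ bits. Accuracies can be stored and compared exactly through their sixth powers. The bookkeeping, including sorting the anchor sets, takes $\mathrm{poly}(n,\log(1/\varepsilon))$ time per unit of cost.

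**The simulator.** For public coins, a simulator call tosses fresh coins and, in the last round, runs the verifier's decision procedure.

For private coins we use the theorem of Bellare, Goldreich and Petrank (2000). It states that every NP relation has a probabilistic polynomial-time algorithm with an NP oracle which, on any input that has a witness, fails with probability at most a constant less than one and otherwise outputs a uniformly random witness.

We apply it to the relation "this tape is consistent with this transcript", and compute the verifier's reply from the sampled tape. Every transcript that we reach has a consistent tape. With $O(\log T)$ attempts per call, the probability that any call fails is at most $\frac1{12}$. The total failure probability is at most $\frac13$. ∎

### A.6 Proof of Corollary 4

**Lower bound.** Taking $H=0$ in Eqn. 6 gives $\Omega(\varepsilon^{-2})$. Taking $H=\lfloor\log(1/(16\varepsilon))/\log(1/\gamma)\rfloor$ gives $T^*(\varepsilon)\ge2K^H=\Omega(\varepsilon^{-\log K/\log(1/\gamma)})$.

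**Upper bound.** Let $\varepsilon<1$. Truncate the process after $m=\lceil\log(1/\varepsilon)/\log(1/\gamma)\rceil$ steps, with terminal payoff $\frac12$. This changes $V(s)$ and each $Q(s,a)$ by at most $\gamma^m/2\le\varepsilon/2$. Hence $\mathrm{Value}(s,\varepsilon/2)$ has error at most $\varepsilon$.

Write $C=C_\kappa$ and $\rho=CK\gamma^z$. Solving Eqn. 3 gives

$$
T_m=CK\sum_{j=0}^{m-1}\rho^j+\rho^m\le CK(m+1)\max\{1,\rho^m\}.
$$

Since $\gamma^m\le\varepsilon$,

$$
\rho^m\varepsilon^{-z}\le(CK)^m\le CK\,\varepsilon^{-\log(CK)/\log(1/\gamma)}.
$$

The cost $T_m(\varepsilon/2)^{-z}$ is therefore at most $8(CK)^2(m+1)\,\varepsilon^{-\beta_+}$.

**The policy.** Let $\pi$ play the action $\hat a$ found by this call, using fresh randomness at every step. Lemma 7 and the truncation bound give $\mathbb E[V(s)-Q(s,\hat a)]\le3\varepsilon/2$ at every state. It follows that

$$
\sup_s\,(V-V^\pi)(s)\le\tfrac32\varepsilon+\gamma\sup_s\,(V-V^\pi)(s).
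$$

Replacing $\varepsilon$ by $\frac23(1-\gamma)\varepsilon$ proves the claim. ∎

### A.7 Proof of Proposition 5

By a *coin for $x$* we mean a procedure that returns an independent bit with mean $x$. The regularized Bellman operator is a $\gamma$-contraction that preserves $[0,1]$-valued functions, so $V$ and $Q$ lie in $[0,1]$.

**Informed draws.** Suppose we have a coin for each $p(a)\in[0,1]$. Draw $a\sim\pi_0$ and $J\sim\mathrm{Poisson}(1/\lambda)$, and flip the coin for $p(a)$ a total of $J$ times. Accept $a$ if every flip is $1$, and otherwise start again.

The acceptance probability is $e^{(p(a)-1)/\lambda}\ge e^{-1/\lambda}$. The output therefore has law $\pi[p]$. By Wald's identity the expected number of flips is at most $M=e^{1/\lambda}/\lambda$.

Differentiating $\Phi$ along the segment from $p'$ to $p$ gives

$$
\Phi(p)-\Phi(p')=\mathbb E\,[p(a)-p'(a)],\qquad t\sim\mathrm{Unif}[0,1],\quad a\sim\pi[tp+(1-t)p'].
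\tag{7}
$$

A flip of the mixture $tp+(1-t)p'$ uses one flip for either $p$ or $p'$.

**The finite-horizon part.** Let $V_0=0$, $Q_j(s,a)=\mathbb E[(1-\gamma)R+\gamma V_{j-1}(s')]$ and $V_j(s)=\Phi(Q_j(s,\cdot))$. We build coins for $Q_j$ and for $\bar V_j=V_j/(1-\gamma^j)$ by induction on $j\ge1$.

- *Coin for $Q_j(s,a)$.* Draw $(R,s')$. With probability $1-\gamma$ return a $\mathrm{Bernoulli}(R)$ bit. With probability $\gamma-\gamma^j$ flip the coin for $\bar V_{j-1}(s')$. Otherwise return $0$.
- *Coin for $\bar V_j(s)$.* Draw $t\sim\mathrm{Unif}[0,1]$, then $a\sim\pi[tQ_j(s,\cdot)]$, then $(R,s')$. With probability $(1-\gamma)/(1-\gamma^j)$ return a $\mathrm{Bernoulli}(R)$ bit. Otherwise flip the coin for $\bar V_{j-1}(s')$.

When $j=1$ the branches involving $\bar V_0$ have probability zero. The first coin is correct by the definition of $Q_j$. The second has mean $\mathbb E[Q_j(s,a)]/(1-\gamma^j)$, which equals $\bar V_j(s)$ by Eqn. 7 with $p'=0$.

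Define $c_0=0$ and $c_j=(M+1)(1+c_{j-1})$. By induction, both coins use at most $c_j$ simulator calls in expectation.

**The correction.** Apply Eqn. 7 with $p=Q(s,\cdot)$ and $p'=Q_j(s,\cdot)$. This gives

$$
V(s)-V_j(s)=\gamma\,\mathbb E\,[V(s')-V_{j-1}(s')],
$$

where $a\sim\pi[tQ+(1-t)Q_j]$ and $s'$ is the next state. Starting from $s$, take such steps for $j=k,k-1,\dots,1$, and let $s_k$ be the endpoint. Since $V_0=0$,

$$
V(s)=(1-\gamma^k)\,\bar V_k(s)+\gamma^k\,\mathbb E\,V(s_k).
\tag{8}
$$

This defines a recursive procedure $\mathrm{Coin}(s)$. With probability $1-\gamma^k$ it flips the coin for $\bar V_k(s)$. Otherwise it runs the walk and returns $\mathrm{Coin}(s_k)$. Whenever the walk needs a flip for $Q$, it draws $(R,s')$ and returns a $\mathrm{Bernoulli}(R)$ bit with probability $1-\gamma$, or $\mathrm{Coin}(s')$ with probability $\gamma$.

Suppose the recursive calls return correct coins. Then Eqn. 8 shows that $\mathrm{Coin}(s)$ is correct. It makes at most $\gamma^k(kM+1)$ recursive calls in expectation, and we choose $k$ so that this is at most $\frac12$. Outside those calls it makes at most $D=c_k+k(1+Mc_k)$ simulator calls in expectation.

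**Termination.** Fix $d$, and let $\mathrm{Coin}_d$ be the procedure in which calls at recursion depth $d$ are answered by ideal coins for $V$. By backward induction on the depth, every call in $\mathrm{Coin}_d$ terminates almost surely and is correct.

Each call uses fresh randomness, so the expected number of calls at depth $i\le d$ is at most $2^{-i}$. The expected number of simulator calls is therefore at most $2D$, for every $d$.

Run $\mathrm{Coin}$ and $\mathrm{Coin}_d$ with the same randomness. They agree until the first call at depth $d$, which occurs with probability at most $2^{-d}$. Letting $d\to\infty$ shows that $\mathrm{Coin}(s)$ terminates almost surely and has mean $V(s)$. By monotone convergence it makes at most $2D$ simulator calls in expectation.

Finally, one informed draw using coins for $Q(s,\cdot)$ samples the optimal policy, with at most $M(1+2D)$ expected simulator calls. The average of $\lceil\varepsilon^{-2}\rceil$ calls to $\mathrm{Coin}(s)$ estimates $V(s)$ with error at most $\varepsilon$. ∎
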